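\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\err}{\operatorname{err}}

\title{Learning Arbitrary Mixtures of Multinomial Logits\\ from Passive Choices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mixture of multinomial logits describes a population in which each of $k$ types picks an item from a slate with probability proportional to its own item weights. Such models are usually fitted to transaction records. There the analyst does not select the slates, and each anonymous customer contributes one choice. Efficient learning guarantees have relied on more than this: slates selected by the learner, several observations of one customer, or conditions on the components.
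We show that, for every fixed $k$, the choice probabilities of any $k$-component mixture on $n$ items can be learned to average total variation error $\epsilon$ in time polynomial in $n$ and $1/\epsilon$. The slates may follow any unknown distribution, or be supplied online by an adaptive adversary. The weights and mixing proportions are unrestricted.
The main step is an explicit polynomial, of bounded degree and with polynomially bounded coefficients, that converts calibration of a forecaster into accuracy even when weight ratios are unbounded.
The exponent of the running time is $2^{O(k^2)}$ in general and $O(k)$ for polynomially bounded ratios. Under the noisy XOR hypothesis it must grow with $k$: polynomial-time learners need $n^{\Omega(\sqrt k)}$ samples, although nearly linearly many suffice without a time limit. For $k\ge3$, an efficient learner cannot itself return a $k$-component mixture unless $\mathsf{NP}\subseteq\mathsf{BPP}$.
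\end{abstract}

\section{Introduction}
\label{sec:intro}

A \emph{multinomial logit} gives each item a positive weight and selects from any offered set, or \emph{slate}, in proportion to these weights. Mixtures of logits have been used to model demand since \citet{boyd1980} and \citet{cardell1980}, and they approximate every random utility model~\citep{mcfadden2000}. A single logit can be fitted by convex optimization, but a mixture has a nonconvex likelihood. \citet{ckt2018} and \citet{tang2020} give algorithms for two components when the learner selects the slates, and leave open the efficient learning of larger mixtures.

This paper settles, for every fixed number of components, the form of this problem posed by observational data. The learner sees slates that it does not control, with one choice from each, and must predict the choice probabilities. Prediction is the appropriate goal because such data need not determine the parameters: if the same slate is always offered, every mixture agrees with a single logit. Two features make the problem hard. Slates may be large and may never repeat, so no choice probability can be measured directly. The weights may also spread over arbitrarily many orders of magnitude, in a different order for each component.

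\paragraph{Contributions.}
\begin{enumerate}[leftmargin=*,itemsep=1pt,topsep=2pt]
\item \textbf{From calibration to accuracy} (Section~\ref{sec:forecaster}). We run a defensive forecaster whose residuals are nearly uncorrelated with every low-degree polynomial in the slate and the forecast. Its forecasts are accurate whenever one such polynomial satisfies a pointwise inequality. The algorithm never has to find this polynomial.
\item \textbf{Polynomial time for arbitrary weights} (Section~\ref{sec:range}). We construct the polynomial for every mixture of $k$ logits (Theorem~\ref{thm:test}). Online and distribution-free learning in time $(n/\epsilon)^{2^{O(k^2)}}$ follow (Theorem~\ref{thm:main}, Corollary~\ref{cor:batch}). If weight ratios are at most $\Lambda$, time $\widetilde O((n\Lambda)^{O(k)}\epsilon^{-4})$ suffices. The general result extends to top-$q$ lists from Plackett--Luce mixtures.
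\item \textbf{Lower bounds} (Section~\ref{sec:lower}). A noisy parity of $r$ bits can be hidden in a mixture of $r(r+2)$ logits with bounded weights. Under the noisy XOR hypothesis, efficient learners therefore need $n^{\Omega(\sqrt k)}$ samples (Theorem~\ref{thm:xor}). A reduction from graph coloring explains why our predictor is not itself a small mixture.
\end{enumerate}
Throughout, $n\ge2$, $\epsilon,\delta\in(0,1)$, and $\TV$ is half the $\ell_1$ distance.

\section{Logit mixtures as choice rules}
\label{sec:setting}

A slate is a nonempty set $S\subseteq[n]$, identified with its indicator vector $z\in\{0,1\}^n$. A \emph{choice rule} $p$ assigns to each slate a probability vector $p(S)=(p_i(S))_{i\in S}$. A \emph{$k$-mixture} is a choice rule
\begin{equation}
\label{eq:mixture}
f_i(S)=\sum_{a=1}^k\pi_a\frac{\theta_{ai}}{\sum_{j\in S}\theta_{aj}},\qquad i\in S,
\end{equation}
where $\pi$ is a probability vector and every $\theta_{ai}$ is a positive real number. It has \emph{range at most $\Lambda$} if $\theta_{aj}/\theta_{ai}\le\Lambda$ for all $a,i,j$. The learner knows $n$ and $k$.

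\paragraph{Online and batch learning.}
In round $t$ of the online problem, an adversary presents a slate $S_t$, which may depend on the whole past. The learner announces a distribution $p^t(S_t)$ on it. A choice $Y_t$ is then drawn from $f(S_t)$ and revealed. The loss is $\TV(p^t(S_t),f(S_t))$.

In the batch problem, the slates are drawn independently from an arbitrary unknown distribution $\mathcal D$. A \emph{learner with error $\epsilon$} receives the pairs $(S_t,Y_t)$ and outputs an efficiently computable choice rule $p$ for which
\[
\err(p):=\E_{S\sim\mathcal D}\TV\bigl(p(S),f(S)\bigr)\le\epsilon
\]
with probability at least $2/3$. Its bounds on time and sample size must not depend on $\mathcal D$ or on the target. This is a multiclass version of the model of \citet{kearns1994}.

\paragraph{The view from one item.}
Fix $i$, and divide the numerator and denominator of each term in~\eqref{eq:mixture} by $\theta_{ai}$. On slates containing $i$,
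\begin{equation}
\label{eq:oneitem}
f_i(S)=\sum_{a=1}^k\frac{\pi_a}{\ell_a(z)},\qquad \ell_a(z)=1+\sum_{j\ne i}\frac{\theta_{aj}}{\theta_{ai}}\,z_j .
\end{equation}
Our upper bounds use only that the $\ell_a$ are affine with constant term one and that all coefficients are nonnegative.

\paragraph{Extension: ranked lists.}
In a Plackett--Luce mixture, a customer of type $a$ chooses repeatedly, without replacement, using the weights $\theta_a$. In the \emph{top-$q$ problem}, every slate has at least $q$ items. The learner observes the first $q$ choices in order and predicts their joint distribution.

\section{A calibrated forecaster and its error via test polynomials}
\label{sec:forecaster}

Fix an integer $d\ge1$. For a slate $z$ and a number $g\in[0,1]$, define
\[
\phi(z,g)=\Bigl(g^e\prod_{j\in A}z_j\Bigr)_{A\subseteq[n],\ |A|\le d,\ 0\le e\le d}\in[0,1]^N,\qquad N\le(d+1)(n+1)^d .
\]
For a polynomial $h$, let $\|h\|$ be the sum of the absolute values of its coefficients. This norm is submultiplicative and does not increase under the substitution $z_j^2=z_j$. It also bounds $|h|$ on $\{0,1\}^n\times[0,1]$.

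\paragraph{The degree-$d$ forecaster.}
The procedure is the defensive forecasting algorithm of \citet{vovk2005}, run separately for each item. It keeps vectors $v_1,\dots,v_n\in\R^N$, initially zero, and handles the slate $S_t$ as follows.
\begin{enumerate}[leftmargin=*,itemsep=1pt,topsep=2pt]
\item For each $i\in S_t$, let $\psi(g)=\langle v_i,\phi(S_t,g)\rangle$. If $\psi(0)\ge0$, put $g_{ti}=0$. Otherwise, if $\psi(1)\le0$, put $g_{ti}=1$. Otherwise take $\lceil\log_2(dNt)\rceil$ bisection steps toward a root of $\psi$ in $[0,1]$, and let $g_{ti}$ be the left endpoint of the final interval.
\item Announce $p^t_i(S_t)=g_{ti}/\sum_{j\in S_t}g_{tj}$, or the uniform distribution if the sum is zero.
\item With $y_{ti}=\one\{Y_t=i\}$, add $(g_{ti}-y_{ti})\,\phi(S_t,g_{ti})$ to $v_i$ for each $i\in S_t$.
\end{enumerate}
Step~1 keeps each $v_i$ of size $O(\sqrt{Nt})$. Thus the residuals $g_{ti}-y_{ti}$ have small correlation with every polynomial $\langle c,\phi\rangle$ of moderate norm.

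\paragraph{Test polynomials.}
A polynomial $h=\langle c,\phi\rangle$ is a \emph{$(d,W,\eta)$-test for item $i$} if $\|h\|\le W$ and
\begin{equation}
\label{eq:test}
h(S,g)\bigl(g-f_i(S)\bigr)\ \ge\ |g-f_i(S)|-\eta\qquad\text{for all }S\ni i\text{ and }g\in[0,1].
\end{equation}
A test may depend on the unknown target, since it appears only in the analysis.

\begin{proposition}[accuracy from tests]
\label{prop:transfer}
Round $t$ of the degree-$d$ forecaster takes $n^{O(d)}\operatorname{polylog}(2t)$ bit operations. Suppose every item has a $(d,W,\eta)$-test. Then, for every adversary and every $T$, with probability at least $1-\delta$,
\begin{equation}
\label{eq:transfer}
L_T:=\frac1T\sum_{t=1}^T\TV\bigl(p^t(S_t),f(S_t)\bigr)\ \le\ n\eta+\frac{W\bigl(n\sqrt{2N}+\sqrt{8\ln(1/\delta)}\bigr)}{\sqrt T}.
\end{equation}
\end{proposition}
The proof is in Appendix~\ref{app:forecaster}. It remains to find tests of constant degree whose norm is polynomial in $n$ and $1/\eta$.

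\section{The role of the weight range \texorpdfstring{$\Lambda$}{Lambda}}
\label{sec:range}

When the range is bounded, clearing denominators gives a test at once. We begin with this case and show why truncating large weights does not extend it. We then construct a test that works for every range.

\paragraph{Bounded range.}
With $Q=\prod_a\ell_a$, the function $Q\cdot(g-f_i)$ is a polynomial of norm at most $2(n\Lambda)^k$. Its product with $g-f_i$ is at least $(g-f_i)^2$.

\begin{proposition}[bounded range]
\label{prop:bounded}
There is $T_0=(n\Lambda)^{O(k)}\epsilon^{-4}\ln(2/\delta)$ with the following property. For every $k$-mixture of range at most $\Lambda$, every adversary and every $T\ge T_0$, the degree-$k$ forecaster has $L_T\le\epsilon$ with probability at least $1-\delta$.
\end{proposition}

\paragraph{Why one cap is not enough.}
Replacing each ratio $\theta_{aj}/\theta_{ai}$ in~\eqref{eq:oneitem} by its minimum with a cap $B$ gives a function $\tilde f$ with $f_i\le\tilde f\le f_i+1/B$. Let $\tilde Q$ be the product of the capped forms. The polynomial $\tilde Q\cdot(g-\tilde f)$ has the wrong sign only for $f_i<g<\tilde f$, but it can be very large there. Suppose $k=3$, $S=\{i,j\}$, and all three ratios $\theta_{aj}/\theta_{ai}$ tend to infinity. At $g=\tilde f/2$,
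\[
\tilde Q\cdot(g-\tilde f)(g-f_i)\longrightarrow-\frac{1+B}{4}.
\]
Raising the cap improves the approximation and worsens the violation of~\eqref{eq:test}.

\paragraph{Using a product over scales.}
We repair the sign error by multiplying in further factors, each with its own cap. The statement allows products of reciprocals, which we need for ranked lists. Put
\begin{equation}
\label{eq:CD}
C=2^{k+1}k+4,\qquad D_k=C^{k+1}+1=2^{O(k^2)}.
\end{equation}

\begin{theorem}[a test for arbitrary weights]
\label{thm:test}
For $a\in[k]$, let $\ell_a(z)=1+\sum_{j=1}^nw_{aj}z_j$ with arbitrary $w_{aj}\ge0$. Let
\[
F(z)=\sum_{A\subseteq[k]}\pi_A\prod_{a\in A}\frac1{\ell_a(z)},\qquad \pi_A\ge0,\quad\sum_A\pi_A\le1 .
\]
For every $M\ge n+1$ there is a polynomial $h(z,g)$, multilinear in $z$ and of degree at most $D_k$ in each of $z$ and $g$, such that $\|h\|\le M^{D_k}$ and
\[
h(z,g)\bigl(g-F(z)\bigr)\ \ge\ |g-F(z)|-\frac6M\qquad\text{for all }z\in\{0,1\}^n,\ g\in[0,1].
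\]
\end{theorem}

\emph{Proof idea.} Take rapidly increasing caps $B_0\ll\dots\ll B_k$. For each $U\subseteq[k]$, form an approximation $F_U$ that drops the forms outside $U$ and caps those inside at $B_{|U|}$. We multiply together powers of the polynomials obtained by clearing denominators in $g-F_U$. The power is one for $U=[k]$ and is even otherwise, with larger powers for smaller sets. On every slate there is an $s$ such that $s$ forms are at most $B_s$ and all others exceed $B_{s+1}$. The corresponding factor is so small on the interval of wrong sign that it offsets all other factors together.

The extra factors create extra roots, and at a root the product detects nothing. However, dropping a nonnegative term can only lower $F$, so every root is at most $F+1/M$. The product therefore still detects every substantial overestimate. This suffices because $|x|=2x_+-x$, where $x_+=\max\{x,0\}$. Appendix~\ref{app:test} gives the details.

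\begin{theorem}[online learning of arbitrary mixtures]
\label{thm:main}
There is $T_0=(n/\epsilon)^{2^{O(k^2)}}\ln(2/\delta)$ with the following property. For every $k$-mixture on $n$ items, every adversary and every $T\ge T_0$, the degree-$D_k$ forecaster has $L_T\le\epsilon$ with probability at least $1-\delta$. Round $t$ takes $n^{2^{O(k^2)}}\operatorname{polylog}(2t)$ bit operations.
\end{theorem}
The forecaster is deterministic and does not use $\epsilon$, $\delta$, $T$, or a bound on the range. Averaging its intermediate rules gives the batch result.

\begin{corollary}[distribution-free learning]
\label{cor:batch}
For every $k$-mixture and every slate distribution, a rule with $\err(p)\le\epsilon$ can be computed, with probability at least $1-\delta$, using $(n/\epsilon)^{2^{O(k^2)}}\operatorname{polylog}(2/\delta)$ samples and time. For the top-$q$ problem, both this statement and Theorem~\ref{thm:main} hold with $kq$ in place of $k$ in the degree and the exponents.
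\end{corollary}
Appendix~\ref{app:learning} proves Proposition~\ref{prop:bounded}, Theorem~\ref{thm:main} and Corollary~\ref{cor:batch}.

\section{Lower bounds from parities and colorings}
\label{sec:lower}

Our exponents grow with $k$, and our predictor is not a mixture of few logits. This section shows that, under standard hypotheses, neither feature can be removed. We first record the sample size that suffices when computation is free.

\paragraph{How many samples suffice.}
Although the weights are unbounded, the class has a small cover.
\begin{proposition}[unrestricted computation]
\label{prop:cover}
There is a learner with error $\epsilon$ for $k$-mixtures that uses $O(nk\epsilon^{-2}\ln(nk/\epsilon))$ samples.
\end{proposition}

\paragraph{How many an efficient learner needs.}
Fix $r\ge3$ and $\rho\in(0,1)$, and draw a uniform secret $x\in\{0,1\}^m$. A \emph{planted sample} is a uniform $r$-tuple $(i_1,\dots,i_r)$ of distinct indices together with a label $y\in\{\pm1\}$ of conditional mean $\rho(-1)^{x_{i_1}+\dots+x_{i_r}}$. A \emph{null sample} has an independent uniform label. The \emph{noisy $r$-XOR hypothesis} states that, for every $\gamma>0$, no randomized polynomial-time algorithm distinguishes $m^{r/2-\gamma}$ planted samples from as many null samples with advantage $1/2$ for all large $m$. Hypotheses of this type go back to \citet{feige2002} and \citet{alekhnovich2003}. The exponent $r/2$ is supported by statistical query and sum-of-squares lower bounds~\citep{fpv2018,kmow2017}.

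\begin{theorem}[a computational--statistical gap]
\label{thm:xor}
Assume the noisy $r$-XOR hypothesis, and let $k\ge r(r+2)$. There are constants $\Lambda$ and $\epsilon>0$, depending only on $r$ and $\rho$, such that the following holds for every $\gamma>0$. No polynomial-time learner with error $\epsilon$ for $k$-mixtures of range at most $\Lambda$ uses only $O(n^{r/2-\gamma})$ samples. This holds even when all slates have $r+1$ items.
\end{theorem}
Taking $r=\lfloor\sqrt{k+1}\rfloor-1$ gives the exponent $\sqrt k/2-O(1)$. If the hypothesis holds for all $r$, then no learner runs in time $G(k,\Lambda,\epsilon)\,n^{O(1)}$, for any function $G$.

\emph{Proof idea.} The reduction has to simulate the entire distribution of the chosen item without knowing the secret. A signed combination of $r$ logits can cancel all dependence on the secret except parities of $r$ bits. Mixing proportions cannot be negative, but each of these logits can be completed to the uniform rule, up to arbitrarily small error, by $r+1$ others. The completions take the place of the negative terms (Appendix~\ref{app:lower}).

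\paragraph{What the learner can output.}
A small mixture that fits suitably chosen slates reveals a graph coloring.
\begin{proposition}[learning by mixtures]
\label{prop:proper}
Fix $c\ge k\ge3$. Suppose a learner for $k$-mixtures runs in time polynomial in $n$ and $1/\epsilon$ and outputs a $c$-mixture with rational parameters. Then $k$-colorable graphs can be $c$-colored in randomized polynomial time.
\end{proposition}
For $c=k$, such a learner gives $\mathsf{NP}\subseteq\mathsf{BPP}$. A recent preprint~\citep{openai2026} proves that, for every fixed $c\ge3$, it is NP-hard to find a $c$-coloring of a $3$-colorable graph. Given that result, the same conclusion holds for every constant $c$.

\section{Related work and discussion}
\label{sec:discussion}

\paragraph{Learning logit mixtures.}
\citet{ckt2018} recover a uniform mixture of two logits from exact choice probabilities on slates of size two and three. \citet{tang2020} treats two components with a known mixing proportion from samples on selected slates, under identifiability and comparability assumptions. \citet{oh2014} allow more components, but use several comparisons from each user and sufficient conditions on the mixture. \citet{hu2022} use choice histories to estimate individual components. The conditional gradient method of \citet{jagabathula2020} applies to transaction data, but each step calls a nonconvex optimization problem. When the learner selects the slates, a single logit with arbitrary weights can be learned on all slates in nearly linear time~\citep{chierichetti2026}, while general random utility models require slates of size $\Theta(\sqrt n)$~\citep{chierichetti2024}. Guarantees for selected slates are incomparable with ours. They can cover every slate, but they do not apply when the slates they query are absent from the data.

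\paragraph{Origins of the techniques.}
The forecaster and its potential argument are due to \citet{vovk2005}. Its guarantee is an online form of low-degree multicalibration~\citep{hebert2018,gopalan2022}. Deducing accuracy from the correlation of residuals with an unknown function underlies the Isotron and GLM-tron algorithms~\citep{kalai2009,kakade2011}. Clearing denominators to linearize a rational fit is classical~\citep{levy1959}, and Proposition~\ref{prop:bounded} is a direct combination of these ideas. Locating an empty window among rapidly growing scales is also familiar in mixture learning~\citep{moitra2010}. The new ingredient is the product in Theorem~\ref{thm:test}, whose extra roots lie on one side of the target.

\citet{chen2019} prove an $n^{\Omega(\sqrt k)}$ statistical query bound for mixtures of product distributions, using components that differ from a symmetric one in a single coordinate. Lemma~\ref{lem:interior} is an analogue for logits. Encoding an index tuple by one block of coordinates per position follows work such as \citet{daniely2021}, and Proposition~\ref{prop:proper} adapts the coloring reduction of \citet{pitt1988}.

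\paragraph{Scope.}
The guarantees assume that the choices are generated by a $k$-mixture, and they bound the average error on the slates that occur. They do not recover the components. The general exponent is far too large for practical use.

\section{Conclusion}
For each fixed number of components, logit mixtures can be learned in polynomial time from single choices on arbitrary slates, with no condition on their parameters. Calibration against polynomials of constant degree is enough, and the algorithm never has to estimate the scale of any weight. The optimal exponent remains open. Under the noisy XOR hypothesis it is $\Omega(\sqrt k)$. It is $O(k)$ for polynomially bounded range, and we do not know whether unbounded range makes it larger.

\clearpage
\appendix

\section{Calibration and accuracy}
\label{app:forecaster}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
\emph{Precision and running time.} In round $t$, each coordinate of $v_i$ has absolute value at most $t$. Hence $|\psi'|\le dNt$ on $[0,1]$. If bisection is used, then $\psi(0)<0<\psi(1)$, and the final interval contains a root and has length at most $1/(dNt)$. Thus $|\psi(g_{ti})|\le1$ in this case. All forecasts $g_{ti}$ are dyadic with $O(\log(dNt))$ bits, so the coordinates of $v_i$ are dyadic with $O(d\log(dNt))$ bits. Exact arithmetic gives the stated running time.

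\emph{Calibration.} In each of the three cases of Step~1,
\[
(g_{ti}-y)\,\psi(g_{ti})\le1\qquad\text{for }y\in\{0,1\};
\]
in the first two cases the product is nonpositive. An update therefore increases $\|v_i\|_2^2$ by
\[
2(g_{ti}-y_{ti})\psi(g_{ti})+(g_{ti}-y_{ti})^2\|\phi(S_t,g_{ti})\|_2^2\le2+N\le2N .
\]
After $T$ rounds, $\|v_i\|_2\le\sqrt{2NT}$. Let $h_i=\langle c_i,\phi\rangle$ be the test for item $i$, and write $h_{ti}=h_i(S_t,g_{ti})$. Since $\|c_i\|_2\le\|h_i\|\le W$,
\begin{equation}
\label{eq:calib}
\sum_{t:\,i\in S_t}h_{ti}(g_{ti}-y_{ti})=\langle c_i,v_i\rangle\le W\sqrt{2NT}.
\end{equation}

\emph{Sampling noise.} Let $\xi_t=\sum_{i\in S_t}h_{ti}(y_{ti}-f_i(S_t))$. The numbers $h_{ti}$ are determined before $Y_t$ is drawn, so $(\xi_t)$ is a martingale difference sequence. Also $|\xi_t|\le2W$, because two probability vectors are at $\ell_1$ distance at most two. By Azuma's inequality, $\sum_t\xi_t\le W\sqrt{8T\ln(1/\delta)}$ with probability at least $1-\delta$. On this event, \eqref{eq:test} and~\eqref{eq:calib} give
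\begin{align*}
\sum_{t=1}^T\sum_{i\in S_t}|g_{ti}-f_i(S_t)|
&\le n\eta T+\sum_{t=1}^T\sum_{i\in S_t}h_{ti}(g_{ti}-y_{ti})+\sum_{t=1}^T\xi_t\\
&\le n\eta T+nW\sqrt{2NT}+W\sqrt{8T\ln(1/\delta)} .
\end{align*}

\emph{Normalization.} Write $g_t=(g_{ti})_{i\in S_t}$. Whether or not $g_t$ is zero,
\[
\|p^t(S_t)-g_t\|_1=\Bigl|1-\sum_{i\in S_t}g_{ti}\Bigr|\le\|g_t-f(S_t)\|_1 .
\]
The triangle inequality gives $\TV(p^t(S_t),f(S_t))\le\|g_t-f(S_t)\|_1$, which proves~\eqref{eq:transfer}.
\end{proof}

\section{The test polynomial for arbitrary weights}
\label{app:test}

For $B\ge1$, define the capped form $\ell_a^B(z)=1+\sum_j\min\{w_{aj},B\}z_j$. For $z\in\{0,1\}^n$ and $M\ge n+1$, it has three properties.
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=1pt,topsep=2pt]
\item $1\le\ell_a^B(z)\le\ell_a(z)$, and $\|\ell_a^B\|\le1+nB\le MB$.
\item If $\ell_a(z)\le B$, then $\ell_a^B(z)=\ell_a(z)$, since no coefficient with $z_j=1$ exceeds $B$.
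\item If $\ell_a^B(z)\ne\ell_a(z)$, then $\ell_a^B(z)\ge B$, since some coefficient with $z_j=1$ was capped. In particular, $\ell_a^B(z)\ge\min\{\ell_a(z),B\}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
\emph{Construction.} With $C$ as in~\eqref{eq:CD}, set
\[
B_s=M^{C^s},\qquad e_s=C^{k-s},\qquad s=0,\dots,k .
\]
Then $M=B_0<\dots<B_k$. The exponent $e_k$ equals one, and all other $e_s$ are even. For $U\subseteq[k]$ with $|U|=s$, define
\[
Q_U=\prod_{a\in U}\ell_a^{B_s},\qquad
F_U=\sum_{A\subseteq U}\pi_A\prod_{a\in A}\frac1{\ell_a^{B_s}},
\]
and the polynomial
\[
P_U(z,g)=Q_U\cdot(g-F_U)=gQ_U-\sum_{A\subseteq U}\pi_A\prod_{a\in U\setminus A}\ell_a^{B_s}.
\]
Finally, put
\[
H=\prod_{U\subseteq[k]}P_U^{\,e_{|U|}},\qquad R=\sum_{U\subseteq[k]}e_{|U|}=(C+1)^k,\qquad h=2M^RH-1 .
\]
Since $k/C\le1/4$, we have $R\le\exp(1/4)\,C^k\le2C^k$.

\emph{Basic estimates.} Fix $z\in\{0,1\}^n$ and $g\in[0,1]$, and omit these arguments. By (a), $F$ and all $F_U$ lie in $[0,1]$. For $|U|=s$, (a) also gives $1\le Q_U\le(MB_s)^k\le M^{2kC^s}$. Each of the $2^k$ factors $Q_U^{e_{|U|}}$ is therefore at most $M^{2kC^k}$, and
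\begin{equation}
\label{eq:Qbound}
\prod_UQ_U^{\,e_{|U|}}\le M^{2^{k+1}kC^k}=M^{(C-4)C^k}.
\end{equation}
By (c), each product $\prod_{a\in A}1/\ell_a^{B_s}$ either equals its uncapped value or is at most $1/B_s\le1/M$. The terms of $F$ missing from $F_U$ are nonnegative. Together with (a), this shows
\begin{equation}
\label{eq:oneside}
F_U\le F+\frac1M\quad\text{for every }U,\qquad\qquad F\le F_{[k]} .
\end{equation}

\emph{Overestimates are detected.} Suppose $g\ge F+2/M$. By~\eqref{eq:oneside} and $Q_U\ge1$, every $P_U$ is at least $1/M$. Hence
\begin{equation}
\label{eq:detect}
g\ge F+2/M\quad\Longrightarrow\quad M^RH\ge1 .
\end{equation}

\emph{Sign errors are small.} Suppose $H\cdot(g-F)<0$. All exponents except that of $P_{[k]}$ are even, so $(g-F_{[k]})(g-F)<0$. By~\eqref{eq:oneside}, this means $F<g<F_{[k]}$.

Let $s$ be the largest integer in $\{0,\dots,k\}$ such that at least $s$ of the numbers $\ell_1,\dots,\ell_k$ are at most $B_s$. It exists because $s=0$ qualifies. If $s=k$, then (b) gives $F_{[k]}=F$, a contradiction. So $s<k$. Choose a set $V$ of $s$ indices with $\ell_a\le B_s$. By maximality of $s$, at most $s$ indices have $\ell_a\le B_{s+1}$, and those in $V$ already do. Therefore
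\[
\ell_a\le B_s\quad(a\in V),\qquad\qquad \ell_a>B_{s+1}\quad(a\notin V).
\]
By (b), the terms indexed by $A\subseteq V$ are the same in $F_V$, $F$ and $F_{[k]}$. In particular $F_V\le F$. Every other product in $F_{[k]}$ has a factor $1/\ell_a^{B_k}$ with $a\notin V$, and (c) gives $\ell_a^{B_k}\ge\min\{\ell_a,B_k\}\ge B_{s+1}$. Thus
\[
F_V\le F<g<F_{[k]}\le F_V+\frac1{B_{s+1}} .
\]
It follows that $|g-F_V|^{e_s}\le B_{s+1}^{-e_s}=M^{-C^{k+1}}$. Using $|g-F_U|\le1$ for $U\ne V$, and then~\eqref{eq:Qbound}, we obtain
\[
|H|\le M^{(C-4)C^k}M^{-C^{k+1}}=M^{-4C^k}.
\]
Since $R\le2C^k$,
\begin{equation}
\label{eq:small}
H\cdot(g-F)<0\quad\Longrightarrow\quad M^R|H|\le M^{-2C^k}\le\frac1M .
\end{equation}

\emph{The test inequality.} We claim that
\begin{equation}
\label{eq:plus}
M^RH\cdot(g-F)\ge(g-F)_+-\frac3M .
\end{equation}
If $g\ge F+2/M$, this follows from~\eqref{eq:detect}. Otherwise the right side is at most $-1/M$, and the left side is at least $-1/M$ by~\eqref{eq:small} and $|g-F|\le1$. From~\eqref{eq:plus},
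\[
h\cdot(g-F)\ge2(g-F)_+-\frac6M-(g-F)=|g-F|-\frac6M .
\]

\emph{Degree and norm.} Each $P_U$ has degree one in $g$ and at most $k$ in $z$. So $h$ has degree at most $kR\le2kC^k\le D_k$ in each. By (a) and $\sum_A\pi_A\le1$, we have $\|P_U\|\le2M^{2kC^{|U|}}$. Submultiplicativity gives
\[
\|H\|\le2^RM^{(C-4)C^k}\le M^{(C-2)C^k}.
\]
As $M\ge3$, it follows that $\|h\|\le2M^{C^{k+1}}+1\le M^{D_k}$. Finally, substituting $z_j^2=z_j$ makes $h$ multilinear in $z$. This preserves its values on $\{0,1\}^n$ and increases neither its degree nor its norm.
\end{proof}

\section{Online and batch guarantees}
\label{app:learning}

If $n\eta\le\epsilon/2$, the right side of~\eqref{eq:transfer} is at most $\epsilon$ whenever
\begin{equation}
\label{eq:T0}
T\ge\frac{4W^2\bigl(n\sqrt{2N}+\sqrt{8\ln(1/\delta)}\bigr)^2}{\epsilon^2}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Fix $i$. Each form in~\eqref{eq:oneitem} has norm at most $n\Lambda$. With $M=n/(2\epsilon)$, let $h$ be the multilinearization of
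\[
M\Bigl(g\prod_a\ell_a-\sum_a\pi_a\prod_{b\ne a}\ell_b\Bigr).
\]
It has degree at most $k$ in each of $z$ and $g$, and $\|h\|\le2M(n\Lambda)^k$. On slates containing $i$,
\[
h\cdot(g-f_i)=M(g-f_i)^2\prod_a\ell_a\ge M(g-f_i)^2\ge|g-f_i|-\frac1{4M}.
\]
So $h$ is a test with $d=k$, $W=n(n\Lambda)^k/\epsilon$ and $\eta=\epsilon/(2n)$. Substitute these values in~\eqref{eq:T0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each item $i$, apply Theorem~\ref{thm:test} to~\eqref{eq:oneitem}, with $w_{ai}=0$, $\pi_{\{a\}}=\pi_a$, all other $\pi_A$ equal to zero, and $M=\lceil12n/\epsilon\rceil$. This gives a $(D_k,M^{D_k},6/M)$-test, and $6n/M\le\epsilon/2$. Since $n/\epsilon\ge2$ and $N\le(D_k+1)(n+1)^{D_k}$, the right side of~\eqref{eq:T0} is at most $(n/\epsilon)^{O(D_k)}\ln(2/\delta)$. Proposition~\ref{prop:transfer} gives both claims.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:batch}]
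The state of the forecaster before round $t$ defines a choice rule $p^t$ on all slates, through Steps~1 and~2. It is independent of $S_t$. The differences $\err(p^t)-\TV(p^t(S_t),f(S_t))$ thus form a martingale difference sequence bounded by one. With probability at least $1-\delta/2$, their average is at most $\sqrt{2\ln(2/\delta)/T}$. Apply Theorem~\ref{thm:main} with $\epsilon/2$ and $\delta/2$, and also take $T\ge8\ln(2/\delta)/\epsilon^2$. Then $T^{-1}\sum_t\err(p^t)\le\epsilon$ with probability at least $1-\delta$. By convexity, $p=T^{-1}\sum_tp^t$ has error at most $\epsilon$. It is evaluated from the $T$ stored states within the stated time.

For the top-$q$ problem, keep one vector $v_\sigma$ for each list $\sigma=(i_1,\dots,i_q)$ of distinct items. In each round, forecast the lists contained in the slate. On slates containing $\sigma$, its probability is
\[
\sum_{a=1}^k\pi_a\prod_{b=1}^q\frac1{\ell_{a,b}(z)},\qquad
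\ell_{a,b}(z)=1+\sum_{j\notin\{i_1,\dots,i_b\}}\frac{\theta_{aj}}{\theta_{ai_b}}\,z_j .
\]
This is a function of the type in Theorem~\ref{thm:test}, with $kq$ forms. Apart from the value of $N$, the proof of Proposition~\ref{prop:transfer} uses $n$ only to bound the number of outcomes, which is now at most $n^q$. Take $d=D_{kq}$ and $M=\lceil12n^q/\epsilon\rceil$, and repeat the preceding arguments.
\end{proof}

\section{Sample bounds and hardness}
\label{app:lower}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
\emph{A cover.} In each component, sort the weights and replace each ratio of consecutive weights by its minimum with $n/\epsilon$. Given $S$, let $S'$ consist of the items of $S$ that no shortened ratio separates from the heaviest item of $S$. Ratios within $S'$ are unchanged, and $S\setminus S'$ has probability at most $\epsilon$ both before and after the change. So the choice distribution moves by at most $\epsilon$ in total variation. After rescaling, the log-weights lie in $[0,n\ln(n/\epsilon)]$. Rounding them down to multiples of $\epsilon$ costs at most another $\epsilon$. So does rounding $\pi$ to a probability vector with denominator $\lceil k/\epsilon\rceil$. We obtain a fixed family $\mathcal F$ of $(nk/\epsilon)^{O(nk)}$ rules containing some $p^*$ with $\err(p^*)\le3\epsilon$.

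\emph{Selection.} We use the minimum distance method~\citep{devroye2001}. Each ordered pair $p,p'\in\mathcal F$ defines sets $A(S)=\{i\in S:p_i(S)>p'_i(S)\}$. For a rule $p$, let
\[
\Delta(p)=\max_A\Bigl|\E\Bigl[\one\{Y\in A(S)\}-\sum_{i\in A(S)}p_i(S)\Bigr]\Bigr|,
\]
where the maximum runs over these $|\mathcal F|^2$ choices. By Hoeffding's inequality, $O(\epsilon^{-2}\ln|\mathcal F|)$ samples estimate $\Delta$ within $\epsilon$ on all of $\mathcal F$, with probability at least $2/3$. The empirical minimizer $\hat p$ then has $\Delta(\hat p)\le\Delta(p^*)+2\epsilon$, and $\Delta(p^*)\le3\epsilon$. The sets defined by the pair $(\hat p,p^*)$ give $\E\TV(\hat p(S),p^*(S))\le\Delta(\hat p)+\Delta(p^*)\le8\epsilon$. Hence $\err(\hat p)\le11\epsilon$, and we rescale $\epsilon$.
\end{proof}

\paragraph{Symmetric tables.}
Fix $K\ge2$. A \emph{table} assigns to each $b\in\{0,1\}^K$ a distribution $P(\cdot\mid b)$ on $[K]$. Write $u=\sum_jb_j$. The table is \emph{symmetric} if $P(j\mid b)$ depends only on $b_j$ and $u$. A \emph{logit table} has the form $P(j\mid b)=\omega_j(b_j)/\sum_l\omega_l(b_l)$, with positive weights $\omega_j(0),\omega_j(1)$.

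\begin{lemma}[tables near uniform]
\label{lem:interior}
There are $\Lambda$ and $\tau>0$, depending only on $K$, such that every symmetric table with $\max_{j,b}|P(j\mid b)-1/K|\le\tau$ is a convex combination of $K^2-1$ logit tables with weights in $[1,\Lambda]$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the affine space of real arrays $P(j\mid b)$ that depend only on $(b_j,u)$ and sum to one over $j$. The numbers $\mu(u)=\sum_{j:b_j=1}P(j\mid b)$, $1\le u\le K-1$, are free coordinates on $\mathcal A$. So $\mathcal A$ has dimension $K-1$. Let $P_0$ be the uniform table, for which $\mu(u)=u/K$.

For $\beta=2,\dots,K$, consider the symmetric logit table
\[
R_\beta(j\mid b)=\frac{\beta^{b_j}}{K+(\beta-1)u}.
\]
The coordinates of $R_\beta-P_0$ are
\[
\frac{\beta u}{K+(\beta-1)u}-\frac uK=\frac{u(K-u)}{K}\cdot\frac1{u+K/(\beta-1)} .
\]
Up to nonzero factors depending only on $u$, these form a Cauchy matrix with distinct nodes, which is nonsingular. The $K-1$ vectors $R_\beta-P_0$ are therefore a basis for the directions of $\mathcal A$.

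For $J\in[K]$, modify $R_\beta$ by changing the single weight $\omega_J(0)$ from $1$ to $\Lambda$. Let $G_{\beta,\Lambda}$ be the average of these $K$ logit tables. It commutes with permutations of $[K]$, so it is symmetric. If $b_J=1$, the $J$th modified table agrees with $R_\beta$ at $b$. If $b_J=0$, it tends to the point mass at $J$ as $\Lambda\to\infty$. Hence
\[
G_{\beta,\Lambda}(j\mid b)\longrightarrow G_\beta(j\mid b)=\frac{1-b_j}{K}+\frac uK\,R_\beta(j\mid b).
\]
For both values of $b_j$,
\[
R_\beta(j\mid b)+(\beta-1)G_\beta(j\mid b)=\frac{\beta^{b_j}+(\beta-1)(1-b_j)}{K}=\frac\beta K .
\]
Thus $G_\beta-P_0=-(R_\beta-P_0)/(\beta-1)$. The points $R_\beta$ and $G_\beta$ lie on opposite sides of $P_0$ along each basis direction, so $P_0$ is interior, within $\mathcal A$, to their convex hull. This property survives a sufficiently small perturbation of the points within $\mathcal A$. It therefore holds with $G_{\beta,\Lambda}$ in place of $G_\beta$ for some $\Lambda\ge K$. The resulting convex hull uses $(K-1)(K+1)$ logit tables.
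\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xor}]
\emph{The target.} Put $K=r+1$, so that $K^2-1=r(r+2)$, and take $\Lambda,\tau$ from Lemma~\ref{lem:interior}. Choose a rational $\kappa\in(0,1/K]$ such that $\alpha=\kappa\rho/K\le\tau/2$. Define
\[
\chi_j(b)=(-1)^{u-b_j},\qquad\bar\chi(b)=\frac1K\sum_{l=1}^K\chi_l(b),\qquad
P(j\mid b)=\frac1K+\alpha\bigl(\chi_j(b)-\bar\chi(b)\bigr).
\]
Here $\chi_j$ is the parity of the $r$ bits other than $b_j$. The table $P$ is symmetric and within $\tau$ of uniform, so it is a mixture of $K^2-1$ logit tables.

Take the $n=Km$ items $(j,i)\in[K]\times[m]$. Given the secret $x$, a logit table $\omega$ defines a logit in which item $(j,i)$ has weight $\omega_j(x_i)$. We obtain a $k$-mixture $f$ of range at most $\Lambda$, padding with zero mixing proportions if necessary. Let $\mathcal D$ be the law of $S=\{(1,i_1),\dots,(K,i_K)\}$ for a uniform tuple of distinct indices. On this slate, $f$ chooses $(j,i_j)$ with probability $P(j\mid x_{i_1},\dots,x_{i_K})$.

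\emph{Simulating a choice.} Take an XOR sample with label $y$. Draw $J$ uniformly from $[K]$, and insert a uniform new index at position $J$ of the $r$-tuple. The resulting $K$-tuple is uniform and independent of $J$. Output its slate, and choose position $j$ with probability
\[
\frac1K+\kappa y\Bigl(\one\{j=J\}-\frac1K\Bigr).
\]
These numbers are nonnegative and sum to one. For a planted sample, the mean of $y$ given $x$, the $K$-tuple and $J$ is $\rho\chi_J$. Averaging over $J$ gives exactly $P$, so the output has the law of an example from $(\mathcal D,f)$. For a null sample, the choice is uniform on the slate.

\emph{Distinguishing.} Run the supposed learner with $\epsilon=\alpha/8$ on simulated examples, and let $p$ be its output. For a fresh simulated example $(S,Y)$, put $Z=p_Y(S)-1/K$. In the null case, $\E Z=0$ for every choice rule $p$.

In the planted case, the fraction of ones in $x$ lies in $[1/3,2/3]$ with probability $1-o(1)$. For such $x$, the $K\ge4$ bits of a random slate are all equal with probability at most $2(2/3)^4<1/2$. Write $\Delta(S)$ for $f(S)$ minus the uniform distribution on $S$. Then $\|\Delta(S)\|_\infty\le2\alpha$, and
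\[
\|\Delta(S)\|_2^2=\alpha^2K(1-\bar\chi^2)=\frac{4\alpha^2u(K-u)}K\ge2\alpha^2\qquad\text{if }0<u<K .
\]
If also $\err(p)\le\epsilon$, which has probability at least $2/3$, then
\[
\E Z=\E\langle p(S),\Delta(S)\rangle=\E\|\Delta(S)\|_2^2+\E\langle p(S)-f(S),\Delta(S)\rangle\ge\alpha^2-4\alpha\epsilon=\frac{\alpha^2}2 .
\]
Using $O(\alpha^{-4})$ fresh examples, we estimate $\E Z$ with error less than $\alpha^2/4$ with probability at least $0.99$. Answer ``planted'' if the estimate exceeds $\alpha^2/4$. The advantage is at least $0.99\cdot2/3-0.01-o(1)>1/2$. We may assume $\gamma<1$. The algorithm runs in polynomial time and uses at most $m^{r/2-\gamma/2}$ samples for large $m$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:proper}]
Let $(V,E)$ be a $k$-colorable graph, and use the items $V\cup\{0\}$. Let $\mathcal D$ be uniform on the $m=|V|+|E|$ slates $\{0,v\}$, $v\in V$, and $\{0,u,v\}$, $uv\in E$. Define a rule $f^*$ on these slates. From $\{0,v\}$ it chooses $0$ with probability $1/k$. From $\{0,u,v\}$ it chooses each of $u$ and $v$ with probability $1/2$. Examples from $f^*$ can be generated without knowing a coloring.

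\emph{The rule is a limit of $k$-mixtures.} Fix a proper coloring, and give the $k$ components equal proportions. In component $a$, item $0$ has weight $1$, vertices of color $a$ have weight $1/B$, and other vertices have weight $B$. Let $B\to\infty$. From $\{0,v\}$, item $0$ is chosen in exactly the component of the color of $v$. From $\{0,u,v\}$, the component of the color of $u$ chooses $v$, that of the color of $v$ chooses $u$, and all others choose $u$ and $v$ equally often. So these mixtures converge to $f^*$.

Put $\eta=1/(8kc)$ and $\epsilon=\eta/(2m)$. The sample size of the learner does not depend on $B$. For large $B$, the mixture is within $\epsilon$ of $f^*$ on each of the $m$ slates, and the two laws of the whole sample are within $1/10$ in total variation. Run on examples from $f^*$, the learner therefore returns, with probability more than $1/2$, a $c$-mixture $p$ at average distance at most $2\epsilon$ from $f^*$. Such a $p$ is within $\eta$ of $f^*$ on each slate.

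\emph{Reading off a coloring.} Let $\hat\pi_a$ be the proportions of $p$, and let $w_{av}$ be the weight of $v$ divided by the weight of $0$ in component $a$. Since $p_0(\{0,v\})\ge1/k-\eta\ge1/(2k)$, some $a\in[c]$ satisfies $\hat\pi_a/(1+w_{av})\ge1/(2kc)$. Give $v$ this color. If an edge $uv$ had color $a$ at both ends, then $1+w_{au}+w_{av}\le4kc\,\hat\pi_a$, and
\[
p_0(\{0,u,v\})\ge\frac{\hat\pi_a}{1+w_{au}+w_{av}}\ge\frac1{4kc}>\eta .
\]
This is impossible because $f^*_0(\{0,u,v\})=0$. The coloring is therefore proper.
\end{proof}

\end{document}
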